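\documentclass[12pt,leqno]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\C}{\mathbf{C}}
\newcommand{\N}{\mathbf{N}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\begin{center}
{\large\bf A DUALITY BOUND for CHEBYSHEV POLYNOMIALS\\[1ex]
on a SYSTEM of CONTINUA}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We give a short proof of Andrievskii's estimate
$\|T_n\|_K\le c\log(n+1)\capa(K)^n$ for the Chebyshev polynomials of a
finite union $K$ of continua. It rests on duality and the mean value
inequality for one subharmonic function. Combined with the
Poisson--Jensen formula, the same argument removes the logarithm without
any assumption on the shape of the components.
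\end{abstract}

\section{Introduction and Main Results}

Let $K=K^1\cup\dots\cup K^m\subset\C$, where the $K^j$ are pairwise
disjoint compact connected sets, none of which is a single point. For
$n\in\N:=\{1,2,\ldots\}$, the Chebyshev polynomial $T_n$ of $K$ is the
monic polynomial of degree $n$ with the least uniform norm $\|T_n\|_K$.
This norm is at least $\capa(K)^n$, where $\capa$ stands for logarithmic
capacity (see \cite[Theorem 5.5.4]{ran}). Our first aim is a short proof
of the following upper bound of Andrievskii \cite[Theorem 1]{and16}.

\begin{theorem}\label{th1}
There is a constant $c_1=c_1(K)$ such that
\begin{equation}\label{log}
\|T_n\|_K\le c_1\log(n+1)\capa(K)^n,\qquad n\in\N.
\end{equation}
\end{theorem}

We know of two earlier approaches. In \cite{and16} the equilibrium measure
of a level curve is discretized by Totik's method \cite{tot}. (In the
arXiv version this gives $O(\log n)$ for the \emph{logarithm} of
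$\|T_n\|_K/\capa(K)^n$, from which only a power of $n$ seems to follow.)
The proof of \eqref{log} in \cite{and17} corrects Widom's generalized
Faber polynomials by means of Dzjadyk kernels, and joins the components
by Walsh's approximation theorem. None of these tools is needed below,
because we do not construct a trial polynomial.

A further elementary step gives the exact order of $\|T_n\|_K$.

\begin{theorem}\label{th2}
There is a constant $c_2=c_2(K)$ such that
\begin{equation}\label{bdd}
\|T_n\|_K\le c_2\capa(K)^n,\qquad n\in\N.
\end{equation}
If $K$ is connected, then $c_2$ can be taken to be an absolute constant.
\end{theorem}

Inequality \eqref{bdd} was known for arcs and boundary curves that are
smooth \cite{wid}, piecewise smooth \cite{totvar}, quasismooth
\cite[Theorem 2]{and16}, or quasiconformal \cite{and17,andnaz}; see also
\cite[Theorem 4]{and17}. Whether it can fail for a continuum is a question
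of Pommerenke (see \cite[Section 1]{and17}), and for finitely many
components it is \cite[Open Problem 3.1]{csz}. We are not aware of an
earlier solution. Theorem \ref{th2} contains both Theorems 1 and 2 of
\cite{and16}. We state Theorem \ref{th1} separately because its proof is
already complete in Section 3.

The duality we start from is classical \cite{rivsha}; it was recently used
for lower bounds in \cite{berw}. The area integral over a thin layer
between two level curves, and its logarithmic estimate, come from
\cite{and16}. Accounting for several components through the critical
points of the Green function is an idea found in Widom \cite{wid} and in
Jones and Wolff \cite{jonwol}. Kernels of faster decay were used for
quasiconformal boundaries in \cite{and17,andnaz}. Lemma \ref{lem2} is a
form of the standard comparison between the Green function and harmonic
measure, and its proof uses circular projection in the manner of Beurling
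(cf.\ \cite{garmar}).

Filling in the bounded components of $\C\setminus K$ and dilating preserve
both the hypothesis on $K$ and the ratio $\|T_n\|_K/\capa(K)^n$. From now
on we therefore assume that
\[
\Omega:=\C\setminus K\ \text{ is connected},\qquad \capa(K)=1.
\]
We write $D(z,r)$ for the open disk with center $z$ and radius $r$, and
$m_2$ for area.

\section{The Dual Estimate}

Let $\mu$ be the equilibrium measure of $K$, a probability measure, and let
\[
g(\zeta):=\int\log|\zeta-\xi|\,d\mu(\xi),\qquad \zeta\in\C.
\]
We use the following standard facts (see \cite[Sections 3.8, 4.2,
4.4]{ran}). On $\Omega$, the function $g$ is the Green function with pole
at infinity: it is positive and harmonic, and $g(\zeta)=\log|\zeta|+o(1)$
as $\zeta\to\infty$. Since no component of $K$ is a point, $g$ is
continuous in $\C$ and vanishes on $K$. For $s>0$ put
\[
K_s:=\{g=s\},\qquad \Omega_s:=\{s\le g\le 2s\},\qquad
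R:=\diam\{g\le2\}.
\]
The function
\[
h(\zeta):=2\frac{\partial g}{\partial\zeta}(\zeta)
=\int\frac{d\mu(\xi)}{\zeta-\xi}
\]
is analytic in $\Omega$, with $|h|=|\nabla g|$ and $\zeta h(\zeta)\to1$ as
$\zeta\to\infty$.

\begin{lemma}\label{lem1}
The function $h$ has finitely many zeros in $\Omega$, and none if $m=1$.
\end{lemma}

This is classical; a proof is included in Section 3. Let $q$ be the monic
polynomial with these zeros, counted with multiplicity ($q=1$ if there are
none), and let $l:=\deg q$. Then $q/h$ is analytic in $\Omega$. The maximum
principle, applied to $\log|q|-lg$, gives
\begin{equation}\label{bw}
|q|\,e^{-lg}\le\|q\|_K\quad\text{in }\Omega.
\end{equation}

The next estimate will give Theorem \ref{th1} for $p=2$ and Theorem
\ref{th2} for $p=4$.

\begin{theorem}\label{th3}
For each $n\in\N$ there is a probability measure $\sigma$ on $K$ such
that, for $p\in\{2,4\}$,
\begin{equation}\label{dual}
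\|T_n\|_K^{2/p}\le 2\|q\|_K^2\;n^{2/p-1}\int_{\Omega_{1/n}}
\left(\int\frac{d\sigma(z)}{|\zeta-z|^p}\right)^{2/p}dm_2(\zeta).
\end{equation}
\end{theorem}

\begin{proof}
The distance in $C(K)$ from $z^n$ to the polynomials of degree less than
$n$ is $\|T_n\|_K>0$. By the Hahn--Banach and Riesz theorems there is a
complex measure $\nu$ on $K$, of total variation $1$, such that
\[
\int z^k\,d\nu(z)=0\quad(0\le k<n),\qquad \int z^n\,d\nu(z)=\|T_n\|_K.
\]
Let $\sigma:=|\nu|$ and
\[
f(\zeta):=\int\frac{d\nu(z)}{(\zeta-z)^p},\qquad\zeta\in\Omega.
\]
Expanding the kernel in powers of $z/\zeta$, we find that near infinity
\begin{equation}\label{coef}
f(\zeta)=\frac{a}{\zeta^{n+p}}+\cdots,\qquad
a=\binom{n+p-1}{p-1}\|T_n\|_K\ge\frac{n^{p-1}}{(p-1)!}\|T_n\|_K.
\end{equation}
Consider the continuous function
\[
v:=|f|^{2/p}\,\Bigl|\frac qh\Bigr|^2e^{(2n/p-2l)g}\quad\text{in }\Omega.
\]
Since $f$ and $q/h$ are analytic and $g$ is harmonic, $\log v$ is
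subharmonic, and hence so is $v$. At infinity the three factors are
asymptotic to $a^{2/p}|\zeta|^{-2n/p-2}$, $|\zeta|^{2l+2}$, and
$|\zeta|^{2n/p-2l}$. The singularity there is thus removable, and
$v(\infty)=a^{2/p}$.

Let $t\in[1/n,2/n]$ be different from the finitely many critical values of
$g$. The domain $\{g>t\}\cup\{\infty\}$ has smooth boundary $K_t$ and Green
function $g-t$. Its harmonic measure at infinity is therefore
$|h|\,|d\zeta|/(2\pi)$. The mean value inequality for $v$ and \eqref{bw}
yield
\[
a^{2/p}\le\frac1{2\pi}\int_{K_t}v\,|h|\,|d\zeta|
\le\frac{e^{4/p}}{2\pi}\|q\|_K^2\int_{K_t}|f|^{2/p}\,
\frac{|d\zeta|}{|\nabla g|}.
\]
Integrate over $t\in[1/n,2/n]$. Since $|d\zeta|\,dt/|\nabla g|$ is the
element of area (the coarea formula),
\[
\frac{a^{2/p}}{n}\le\frac{e^{4/p}}{2\pi}\|q\|_K^2
\int_{\Omega_{1/n}}|f|^{2/p}\,dm_2.
\]
Now \eqref{dual} follows from \eqref{coef} and
$|f(\zeta)|\le\int|\zeta-z|^{-p}d\sigma(z)$, because
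$e^{4/p}((p-1)!)^{2/p}<4\pi$ for $p=2,4$.
\end{proof}

\section{Two Properties of the Green Function}

Let $\Psi_j(w)=\capa(K^j)\,w+O(1)$, $w\to\infty$, be the conformal mapping
of $\{|w|>1\}$ onto the unbounded component of $\C\setminus K^j$. We use it
to prove Lemma \ref{lem1} and to bound the distance from $\Omega_{1/n}$
to $K$.

\begin{proof}[Proof of Lemma \ref{lem1}]
The function $g\circ\Psi_j$ is positive and harmonic in some annulus
$1<|w|<\rho$, and tends to $0$ as $|w|\to1$. By reflection it extends to a
nonconstant harmonic function in $1/\rho<|w|<\rho$, so its critical points
do not accumulate at the unit circle. Hence the zeros of $h$ do not
accumulate at any $K^j$. Since $\zeta h(\zeta)\to1$, they do not accumulate
in $\Omega\cup\{\infty\}$ either, and their number is finite. If $m=1$,
then $g(\Psi_1(w))=\log|w|$ has no critical points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
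Let $z\in K^j$. The function
$F(u):=\capa(K^j)/(\Psi_j(1/u)-z)=u+\cdots$ is analytic and univalent in
the unit disk, so $|F(u)|\le|u|/(1-|u|)^2$ by Koebe's theorem
\cite[Theorem 1.3]{pom}. For $\zeta=\Psi_j(w)\in\Omega_{1/n}$ we have
$\log|w|\ge g(\zeta)\ge1/n$, because the Green function increases with the
domain. This gives L\"owner's estimate
\[
|\zeta-z|\ge\capa(K^j)\frac{(|w|-1)^2}{|w|}
\ge\capa(K^j)\log^2|w|\ge\frac{\capa(K^j)}{n^2}.
\]
Also $|\zeta-z|\le R$. Using polar coordinates about $z$, we obtain
\[
\int_{\Omega_{1/n}}\frac{dm_2(\zeta)}{|\zeta-z|^2}
\le2\pi\log\frac{Rn^2}{\min_j\capa(K^j)},\qquad z\in K.
\]
Integrating against $d\sigma(z)$ and applying \eqref{dual} with $p=2$
proves \eqref{log}.
\end{proof}

\section{Removal of the Logarithm}

Above, each of about $\log n$ dyadic annuli centered at $z$ may contribute
equally to the integral. The choice $p=4$ lets us weight an annulus by the
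inverse square root of the equilibrium measure it encloses, and these
weights turn out to be summable. Put
\[
\varepsilon:=\frac{\min_j\diam(K^j)}{4R}\le\frac14,\qquad
A:=3+3\log\frac4\varepsilon,
\]
and, for a fixed $z\in K$,
\[
M(r):=\mu(D(z,r)),\qquad N(r):=\int_0^rM(t)\,\frac{dt}t.
\]

\begin{lemma}\label{lem2}
For $z\in K$, $0<r\le2R$, and $|\zeta-z|\le r/2$,
\begin{equation}\label{gNM}
\tfrac13\,g(\zeta)\le N(r)\le A\,M(r).
\end{equation}
\end{lemma}

\begin{proof}
Let $D:=D(z,r)$, and let $H\ge0$ be the harmonic function in $D$ with
boundary values $g$. The Poisson--Jensen formula
\cite[Theorem 4.5.1]{ran} states that for $y\in D$,
\begin{equation}\label{pj}
H(y)=g(y)+\int_DG(y,\xi)\,d\mu(\xi),
\end{equation}
where $G$ is the Green function of $D$:
\[
0\le G(y,\xi)=\log\frac{|r^2-(y-z)\overline{(\xi-z)}|}{r\,|y-\xi|}
\le\log\frac{2r}{|y-\xi|}.
\]
Since $g(z)=0$, we have $H(z)=\int_D\log(r/|\xi-z|)\,d\mu(\xi)=N(r)$. In
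particular $N(r)$ is finite, and by Harnack's inequality
\[
\tfrac13N(r)\le H(y)\le3N(r),\qquad|y-z|\le r/2.
\]
As $g\le H$, the first inequality in \eqref{gNM} follows.

Let $0<t<\varepsilon r$. The component of $K$ containing $z$ has diameter
greater than $2t$, so it contains a point $y$ with $|y-z|=t$. At this point
$g(y)=0$, and \eqref{pj} gives
\[
\tfrac13N(r)\le H(y)\le
\int_D\log\frac{2r}{\bigl|t-|\xi-z|\bigr|}\,d\mu(\xi).
\]
Average over $t\in(0,\varepsilon r)$. For real $b$, the mean of
$\log(2r/|t-b|)$ over this interval is largest when $b$ is its midpoint,
and then equals $1+\log(4/\varepsilon)=A/3$. This proves the second
inequality.
\end{proof}

\begin{lemma}\label{lem3}
Let $U(\zeta):=\int|\zeta-\xi|^{-4}\,d\mu(\xi)$. For $z\in K$ and
$n\in\N$,
\[
\int_{\Omega_{1/n}}\frac{dm_2(\zeta)}{|\zeta-z|^4\sqrt{U(\zeta)}}
\le200\,A^{3/2}\sqrt n.
\]
\end{lemma}

\begin{proof}
For $\zeta\in\Omega_{1/n}$ put $r:=2|\zeta-z|\le2R$, and let $r_0>0$ be the
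least value of $r$ on this compact set. By \eqref{gNM},
$N(r_0)\ge1/(3n)$. Every $\xi\in D(z,r)$ satisfies
$|\zeta-\xi|\le3|\zeta-z|$, so $|\zeta-z|^4U(\zeta)\ge M(r)/81$. Using
\eqref{gNM} again, we get
\[
\frac1{|\zeta-z|^2\sqrt{U(\zeta)}}\le\frac9{\sqrt{M(r)}}
\le9A^{3/2}\frac{M(r)}{N(r)^{3/2}}.
\]
With $\theta:=\arg(\zeta-z)$ we have
$dm_2(\zeta)/|\zeta-z|^2=d\theta\,dr/r$. Moreover, $N$ is Lipschitz on
$[r_0,2R]$ and $N'(r)=M(r)/r$ almost everywhere. Hence the integral is at
most
\[
18\pi A^{3/2}\int_{r_0}^{2R}\frac{N'(r)}{N(r)^{3/2}}\,dr
\le\frac{36\pi A^{3/2}}{\sqrt{N(r_0)}}
\le36\pi A^{3/2}\sqrt{3n}\le200\,A^{3/2}\sqrt n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Take $\sigma$ from Theorem \ref{th3} and let
\[
V(\zeta):=\int\frac{d(\sigma+\mu)(z)}{|\zeta-z|^4},\qquad\zeta\in\Omega.
\]
Since $V\ge U$, we have $\sqrt V\le V/\sqrt U$. The measure $\sigma+\mu$
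has mass $2$, so Fubini's theorem and Lemma \ref{lem3} give
\[
\int_{\Omega_{1/n}}\sqrt V\,dm_2\le
\int\left(\int_{\Omega_{1/n}}
\frac{dm_2(\zeta)}{|\zeta-z|^4\sqrt{U(\zeta)}}\right)d(\sigma+\mu)(z)
\le400\,A^{3/2}\sqrt n.
\]
For $p=4$ the integrand in \eqref{dual} is at most $\sqrt V$. Therefore
\[
\|T_n\|_K^{1/2}\le800\,A^{3/2}\|q\|_K^2,\qquad n\in\N,
\]
which proves \eqref{bdd}, as $A$ and $q$ depend only on $K$.

Finally, let $m=1$. Then $q=1$ by Lemma \ref{lem1}, and $\{g\le2\}$ is a
continuum of capacity $e^2$. Every continuum $E$ satisfies
$\capa(E)\le\diam(E)\le4\capa(E)$ (see \cite[Section 5.3]{ran}). Thus
$\diam(K)\ge1$ and $R\le4e^2$, so that $A\le3+3\log(64e^2)<22$ and the
constant is absolute.
\end{proof}

\end{document}
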